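\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\Gr}{\on{Gr}} \nc{\Bun}{\on{Bun}} \nc{\Hck}{\on{Hck}} \nc{\Ran}{\mathrm{Ran}}
\nc{\Div}{\on{Div}} \nc{\Spa}{\on{Spa}} \nc{\Spd}{\on{Spd}} \nc{\Spec}{\on{Spec}}
\nc{\Proj}{\on{Proj}} \nc{\Sht}{\on{Sht}} \nc{\ord}{\on{ord}} \nc{\Perf}{\mathsf{Perf}}
\nc{\BB}{\mathbb{B}} \nc{\BX}{\mathbb{X}} \nc{\BI}{\mathbb{I}} \nc{\BZ}{\mathbb{Z}}
\nc{\BF}{\mathbb{F}} \nc{\BA}{\mathbb{A}} \nc{\gm}{\mathbb{G}_m}
\nc{\bgm}{\overline{\mathbb{G}}_m}
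\nc{\oh}{\mathcal{O}} \nc{\cE}{\mathcal{E}} \nc{\cF}{\mathcal{F}} \nc{\cV}{\mathcal{V}}
\nc{\et}{\mathrm{\acute{e}t}} \nc{\RG}{R\Gamma}
\DeclareMathOperator*{\colim}{colim}

\title[$\Gr_{G,\Ran}$ is contractible over $\Bun_G$]{$\Gr_{G,\Ran}$ is contractible over $\Bun_G$\\ on the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a nonarchimedean local field of residue characteristic $p$, and let $G$ be a reductive group over $E$. We show that the Beilinson--Drinfeld Grassmannian over the Ran space of the Fargues--Fontaine curve maps to $\Bun_G$ with contractible fibers. It follows that pullback from $\Bun_G$ is fully faithful on $\ell$-adic sheaves, on motives, and on mod $p$ \'etale sheaves. Pullback also preserves coherent cohomology and finite \'etale covers, and for $p$-adic $E$ every line bundle on the Grassmannian descends. The usual comparison with affine spaces fails at the prime $p$, because the ball has infinite mod $p$ cohomology. To get around this, we construct homotopies whose parameter space is a second copy of the Fargues--Fontaine curve.
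\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The affine Grassmannian}\label{intro1}

For an algebraic curve $X$, the Beilinson--Drinfeld Grassmannian $\Gr_{G,\Ran(X)}=\colim_I\Gr_{G,X^I}$ behaves better than its terms. Tao~\cite{T} showed that it is reduced in characteristic zero, although the terms need not be. His goal was to understand coherent sheaves on it, and especially line bundles~\cite{TZ}.

These sheaves matter because the colimit can stand in for $\Bun_G$. The fibers of the map $\Gr_{G,\Ran(X)}\to\Bun_G$ are spaces of rational maps to $G$, and such spaces behave like a point. Beilinson and Drinfeld observed this for functions and line bundles~\cite[4.3]{BD2}. Gaitsgory~\cite{G} proved it for $D$-modules, and Gaitsgory and Lurie~\cite{GL} proved it for $\ell$-adic cohomology. For coherent cohomology in characteristic zero, see~\cite{R}. This contractibility theorem is a basic link between the local and global sides of the geometric Langlands program. Here we prove it for the Fargues--Fontaine curve.

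Let $E$ be a nonarchimedean local field with uniformizer $\pi$ and residue field $\BF_q$ of characteristic $p$. Put $k=\overline{\BF}_q$, and let $\Perf$ be the category of affinoid perfectoid spaces over $k$. Each $S\in\Perf$ has a relative curve $X_S$, whose degree one divisors form the set $\Div^1(S)$. For a connected reductive group $G$ over $E$, let $\Bun_G$ be the stack of $G$-bundles on $X_S$. Our reference for these objects is~\cite{FS}.

For a nonempty finite set $I$, the Hecke stack $\Hck_{G,I}$ classifies divisors $(D_i)\in\Div^1(S)^I$, two $G$-bundles $\cE,\cE'$, and an isomorphism between them away from $\bigcup D_i$ which is meromorphic along $\bigcup D_i$. Fixing $\cE$ to be the trivial bundle gives the $B_{\mathrm{dR}}^+$-affine Grassmannian $\Gr_{G,I}$. We set
\[
\Ran=\colim_I\,(\Div^1)^I,\qquad \Hck_{G,\Ran}=\colim_I\Hck_{G,I},\qquad \Gr_{G,\Ran}=\colim_I\Gr_{G,I}.
\]
The colimits are formed in v-stacks, along the diagonal maps attached to surjections of finite sets. A sheaf on $\Gr_{G,\Ran}$ is thus a compatible family of sheaves on the $\Gr_{G,I}$. Remembering only $\cE'$ gives a map
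\[
\beta:\Gr_{G,\Ran}\to\Bun_G.
\]

\subsection{The main result}\label{intro2}

On a v-stack over $\Spd\breve E$, we write $\oh^\sharp$ for the structure sheaf of the untilt.

\begin{thm}\label{thm-main}
Let $G$ be any connected reductive group over $E$.
\begin{enumerate}[label=(\roman*)]
\item Let $\Lambda$ be a ring killed by a positive integer, which may be divisible by $p$. Then
\[
\beta^*:D_{\et}(\Bun_G,\Lambda)\to D_{\et}(\Gr_{G,\Ran},\Lambda)
\]
is fully faithful. So is $\beta^*$ on solid $\BZ_\ell$-sheaves for $\ell\neq p$, and on Berkovich motives.
\item The functor $\beta^*$ is an equivalence on finite \'etale covers.
\item For every vector bundle $\cV$ on the relative curve over $\Bun_G$, we have
\[
\RG(X_{\Bun_G},\cV)\simeq\RG(X_{\Gr_{G,\Ran}},\beta^*\cV).
\]
Likewise, $\beta^*$ preserves the cohomology of every finite locally free $\oh^\sharp$-module on $\Bun_G\times\Spd\breve E$.
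\item If $E$ is $p$-adic, then $\beta^*$ is an equivalence from invertible $\oh^\sharp$-modules on $\Bun_G\times\Spd\breve E$ to those on $\Gr_{G,\Ran}\times\Spd\breve E$. It is also an isomorphism on all cohomology groups of $\oh^{\sharp\times}$.
\end{enumerate}
\end{thm}

All four parts come from one geometric statement. Let $\BB$ be the closed unit ball. Let $F$ be a completed algebraic closure of $\BF_q(\!(x)\!)$, and let $\BX$ be the quotient of $\Spa F$ by its Frobenius. We use each of $\BB$ and $\BX$ as a unit interval $\BI$. Roughly, a map is \emph{$\BI$-acyclic} if its fibers look like a point to every sheaf of spaces to which $\BI$ looks like a point (Definition~\ref{def-acyclic}).

\begin{thm}\label{thm-geom}
The map $\Hck_{G,\Ran}\to\Bun_G\times\Bun_G$ is both $\BB$-acyclic and $\BX$-acyclic. Hence so is its base change $\beta$.
\end{thm}

As far as we know, these results are new even for $\ell$-adic coefficients. The closest earlier result on the Fargues--Fontaine curve concerns $G=\gm$: Fargues~\cite{F} proved that the fibers of the Abel--Jacobi map in large degree are simply connected, and deduced local class field theory.

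Nothing similar holds for a single $I$, and the failure is worst at $p$. Take $G=\gm$ and $|I|=1$. The geometric fiber of $\Hck_{G,I}$ over $(\oh,\oh(1))$ is a punctured perfectoid disc. It has many functions, and its $H^1$ with $\BF_p$-coefficients is infinite. These classes play the part of the nilpotents in~\cite{T}: they are present at a finite stage and disappear in the colimit.

We record two consequences. Fix an algebraically closed nonarchimedean field $C$ over $k$. For $b,b'\in B(G)$, let $\Sht_{b,b'}$ be the fiber of $\Hck_{G,\Ran}$ over the $C$-point $(\cE_b,\cE_{b'})$. When $b=1$, this is the version with arbitrarily many legs of the moduli space of local shtukas at infinite level.

\begin{cor}\label{cor-sht}
\begin{enumerate}[label=(\roman*)]
\item[ ]
\item Every finite \'etale cover of $\Sht_{b,b'}$ splits. We have $\RG(\Sht_{b,b'},\BZ/n)=\BZ/n$ for all $n\ge1$, and $\RG(\Sht_{b,b'},\oh^\sharp)=C^\sharp$ for each untilt $C^\sharp$ of $C$ over $E$.
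\item Let $\Gr^1\subset\Gr_{G,\Ran}\times\Spa C$ be the open locus where the bundle is geometrically trivial. For every smooth representation $V$ of $G(E)$ on a $\BZ/n$-module, we have $\RG(\Gr^1,V)\simeq\RG_{\mathrm{cts}}(G(E),V)$.
\end{enumerate}
\end{cor}

Next, let $\Bun_G^\eta$ be the stack obtained from $\Bun_G$ by regarding all modifications as isomorphisms (see~\ref{generic}). A sheaf on it is a Hecke-equivariant sheaf on $\Bun_G$. The following says that such sheaves are constant.

\begin{cor}\label{cor-hecke}
For $\Lambda$ as in Theorem~\ref{thm-main}(i), the functor $D_{\et}(\Spd k,\Lambda)\to D_{\et}(\Bun_G^\eta,\Lambda)$ is an equivalence.
\end{cor}

We do not know whether Theorem~\ref{thm-main}(iv) extends to bundles of higher rank.

\subsection{Outline of the proof} The remaining sections go as follows.
\begin{enumerate}[label=\arabic*.]\setcounter{enumi}{1}
\item We set up $\BI$-acyclic maps, and give a criterion for an idempotent semigroup to be contractible.
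\item We match each kind of coefficients with an interval. The ball handles $\ell$-adic sheaves and motives. After base change, $\BX$ becomes a Fargues--Fontaine curve, whose structure sheaf is acyclic. So $\BX$ handles coherent and $p$-torsion coefficients. Line bundles need both intervals.
\item We contract the space of meromorphic maps to $G$. The main point is Lemma~\ref{path}: there is a family of meromorphic functions parameterized by $\BX$ which joins $0$ to $1$. Using it, we contract meromorphic maps to the complement of a hypersurface by adding a function with a very deep pole. A norm computation handles tori, and the big cell handles $G$.
\item We contract $\Ran$ and deduce the results of~\ref{intro2}.
\end{enumerate}

\subsection{Attribution}
The passage from open subsets of affine space to $G$ through a Zariski cover follows Gaitsgory~\cite{G}, who credits the underlying idea to Drinfeld. The comparison between Ran spaces and generic data follows Barlev~\cite{Ba}. Tori are reduced to induced tori in~\cite{GL}, by a different argument. Lemma~\ref{semigroup} adapts an argument of Beilinson and Drinfeld~\cite[3.4.1]{BD1}, and the same union operation is a main tool in~\cite{T}. Localization at an interval is due to Morel and Voevodsky~\cite{MV}. Scholze uses symmetric powers to produce ball homotopies in~\cite[Sect.~5]{S2}. The acyclicity of $\BX$ is a form of Drinfeld's lemma, as in~\cite{W,K}; what we add is its use as a parameter space for homotopies.

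\section{Acyclic maps}\label{sec-acyclic}

We work with a fixed cutoff cardinal, as in~\cite[Sect.~4]{S1}. A \emph{presheaf} is a presheaf of spaces on $\Perf$. A \emph{sheaf} is a hypercomplete v-sheaf, and `locally' always refers to the v-topology. A sheaf $\cF$ on a presheaf $Z$ is a sheaf on the category of affinoids over $Z$. For $Y\to Z$, we put $\cF(Y)=\lim_{S\to Y}\cF(S)$.

\subsection{Intervals}
An \emph{interval} is a presheaf of sets $\BI$ which is locally nonempty.

\begin{defn}\label{def-acyclic}
\begin{enumerate}[label=(\roman*)]
\item[ ]
\item A sheaf $\cF$ on $Z$ is \emph{$\BI$-invariant} if $\cF(S)\to\cF(S\times\BI)$ is an equivalence for every affinoid $S\to Z$.
\item A map $f:Y\to Z$ is \emph{$\BI$-acyclic} if, for every affinoid $S\to Z$ and every $\BI$-invariant sheaf $\cF$ on $S$, the map $\cF(S)\to\cF(Y\times_ZS)$ is an equivalence. We then also say that $Y$ is \emph{$\BI$-contractible} over $Z$.
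\end{enumerate}
\end{defn}

We use (i) for sheaves of complexes as well. Such a sheaf $\cF$ is invariant exactly when all the sheaves of spaces $\Omega^\infty(\cF[n])$ are. An abelian sheaf $A$ is called invariant if $S\mapsto\RG(S,A)$ is. A complex of v-sheaves is the limit of its truncations $\tau^{\ge-n}$, so it is invariant as soon as its cohomology sheaves are.

\subsubsection{Basic properties}\label{basic}
Fix $\BI$ and drop it from the terminology.
\begin{enumerate}[label=(\roman*)]
\item Invariance is a local condition. It is preserved by limits, retracts, restrictions and direct images. For direct images, note that an invariant $\cF$ satisfies $\cF(Y)\simeq\cF(Y\times\BI)$ for every presheaf $Y$.

\item If $f:Y\to Z$ is acyclic and $\cF$ is invariant on $Z$, then $\cF\to f_*f^*\cF$ is an equivalence, so $\cF(Z)\simeq\cF(Y)$. Hence acyclic maps are stable under composition as well as base change. Since $\cF\to f_*f^*\cF$ is a map of sheaves, acyclicity is local on the target and depends only on the sheafification of $f$.

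\item For an affinoid $S$, the inclusion of invariant sheaves into presheaves over $S$ has a left adjoint $L$. It preserves finite products, because the internal Hom from any presheaf to an invariant sheaf is an invariant sheaf. It commutes with restriction along $S'\to S$, because restriction and its right adjoint both preserve invariant sheaves. Therefore $Y$ is contractible over $S$ if and only if $LY\simeq *$. In particular, finite products of contractible presheaves are contractible.

\item A \emph{homotopy} over $S$ is a map $Y\times\BI\to Y'$ together with two points of $\BI(S)$. The two resulting maps $Y\to Y'$ become homotopic after applying $L$.

\item A colimit of contractible presheaves over a weakly contractible category is contractible. So is the colimit of a sequence $Y_0\to Y_1\to\cdots$ in which each $LY_i\to LY_{i+1}$ factors through $*$. To see the latter, insert $*$ between consecutive terms and pass to the cofinal subsequence of points.
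\end{enumerate}

\begin{lem}\label{surj}
Every section of $LY$ comes locally from a section of $Y$.
\end{lem}
\begin{proof}
Let $\cF\subset LY$ be the subsheaf of sections which come locally from $Y$. A section of $\cF$ over $S'\times\BI$ comes from a section of $LY$ over $S'$. That section lies in $\cF$, because $\BI$ is locally nonempty. Thus $\cF$ is invariant. By the universal property of $LY$, its identity map factors through $\cF$.
\end{proof}

\subsection{Idempotent semigroups}

\begin{lem}\label{semigroup}
Let $M$ be a locally nonempty presheaf of sets over $S$, with a commutative, associative and idempotent operation $\cup$. Suppose that any two sections of $M$, over any $S'\to S$, become locally homotopic in $LM$.
\begin{enumerate}[label=(\roman*)]
\item $M$ is contractible.
\item Every locally nonempty sub-presheaf $J\subset M$ with $J\cup M\subset J$ is contractible.
\end{enumerate}
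\end{lem}
\begin{proof}
(i) Working locally, choose a base point in $M(S)$. The operation and the three identities are then pointed, so they pass to the pointed sheaf $LM$. By Lemma~\ref{surj} and the hypothesis, the sheaf $\pi_0(LM)$ is a point.

For $n\ge1$, the operation induces a homomorphism $\pi_n\times\pi_n\to\pi_n$ of homotopy sheaves. By commutativity, it has the form $(a,b)\mapsto e(a)e(b)$ for an endomorphism $e$. Associativity gives $e\circ e=e$, and idempotence gives $a=e(a)^2$. Applying $e$ to the last equation gives $e(a)=e(a)^2$. Hence $e(a)=1$ and $a=1$. Since $LM$ is hypercomplete, it is a point.

(ii) Working locally, choose $j_0\in J(S)$. By (i), the projection $J\times M\to J$ becomes an equivalence after applying $L$. So its sections $j\mapsto(j,j)$ and $j\mapsto(j,j_0)$ become homotopic. Composing with $\cup$ shows that the identity of $LJ$ is homotopic to the map induced by $j\mapsto j\cup j_0$. This map factors through $LM\simeq *$.
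\end{proof}

\section{Two intervals}\label{sec-intervals}

\subsection{Facts about the curve}\label{facts}
A \emph{geometric point} is a map from some $\Spa(C,C^+)$ with $C$ an algebraically closed field. Put $H_d(S)=H^0(X_S,\oh(d))$, and let $H_d^*(S)$ consist of the sections which are nonzero at every geometric point of $S$. We use the following results from~\cite{FF,FS}.
\begin{enumerate}[label=(C\arabic*)]
\item\label{c1} The sections of a vector bundle on $X_S$ form a v-sheaf over $S$ whose zero section is a closed immersion \cite[II.2.1, II.2.16]{FS}. So the locus in $S$ where a section is nonzero is open, and a section which is zero at all geometric points is zero.

\item\label{c2} At a geometric point, the ring $\bigoplus_dH_d(C)$ is a domain which does not depend on $C^+$, and its $\Proj$ is a Dedekind scheme. An element of $H_d^*(C)$ has exactly $d$ zeros, counted with multiplicity, and they determine it up to $E^\times$. The $E$-vector space $H_1(C)$ is infinite-dimensional, and $\RG(X_C,\oh)=E$ \cite[Sect.~II.2]{FS}.

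\item\label{c3} For $S=\Spa(R,R^+)$ there is a natural bijection $\tau:R^{\circ\circ}\to H_1(S)$ with $\tau(0)=0$ \cite[II.2.2]{FS}. Hence $H_1^*$ is represented by $\Spa k(\!(x^{1/p^\infty})\!)$.

\item\label{c4} The sheaf $\Div^1=H_1^*/\underline{E}^\times$ is separated. Multiplication identifies $H_d^*/\underline{E}^\times$ with the quotient sheaf $(\Div^1)^d/\Sigma_d$ \cite[II.1.21, II.2.4, II.3.6]{FS}. In particular, for $d\ge1$, a section of $H_d^*$ is locally a product of $d$ sections of $H_1^*$.

\item\label{c5} Vector bundles, their cohomology, and $G$-bundles are the same on $X_S$ as on the scheme $\Proj\bigoplus_dH_d(S)$ \cite[II.2.7]{FS}. For $s\in H_d^*(S)$ with $d\ge1$, let $U_s$ be the affine open subscheme where $s$ is invertible. An isomorphism of $G$-bundles away from the divisor of $s$, meromorphic along it, is therefore the same as an isomorphism over $U_s$.

\item\label{c6} Locally on $S$, every $G$-bundle is trivial over $U_t$ for some $t\in H_1^*(S)$ \cite[III.3.1]{FS}. At a geometric point, every $G$-bundle is isomorphic to some $\cE_b$, and these bundles are defined over $\Spd k$ \cite[III.2.2]{FS}.
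\end{enumerate}

\subsubsection{The intervals}\label{def-intervals}
Recall that $F$ is a completed algebraic closure of $\BF_q(\!(x)\!)$. Let $\varphi$ be its $q$-th power map. We define
\[
\BB(S)=\oh^+(S),\qquad \BX(S)=\on{Hom}_{\BF_q}(S,\Spa F)/\varphi^\BZ .
\]
Choose an embedding $k\subset F$, and let $S_0\in\Perf$ be the resulting space $\Spa(F,\oh_F)$. A pseudo-uniformizer on $S$ gives a map $S\to\Spa k(\!(x^{1/p^\infty})\!)$, which lifts to $S_0$ on a pro-\'etale cover. Thus every $S$ maps locally to $S_0$, and $\BX$ is an interval.

\subsection{The ball}\label{ball}
The following facts about $\BB$ are known.
\begin{enumerate}[label=(B\arabic*)]
\item\label{b1} \'Etale sheaves killed by an integer prime to $p$ are $\BB$-invariant. This expresses the cohomological smoothness and acyclicity of the ball \cite[Sect.~24]{S1}. Solid $\BZ_\ell$-sheaves are then $\BB$-invariant too. Indeed, on an affinoid they are filtered colimits of cofiltered limits of constructible sheaves, with vanishing higher limits \cite[Sect.~VII.1]{FS}.

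\item\label{b2} Effective Berkovich motives are by definition ball-invariant arc-hypersheaves, and general motives are obtained from them by inverting the Tate twist~\cite{S2}. They are defined on v-stacks in \cite[Sect.~2]{S3}. Hence, for motives $M,N$ on a v-stack, $S\mapsto R\!\on{Hom}(M|_S,N|_S)$ is a $\BB$-invariant sheaf.

\item\label{b3} The abelian sheaf $\bgm=\oh^\times/(1+\oh^{\circ\circ})$ is $\BB$-invariant.
\end{enumerate}
Statement~\ref{b3} is proved for the arc-topology in \cite[Prop.~5.17]{S2}, where $\bgm[-1]$ is identified with the effective motive $\BZ(1)$. To pass to the v-topology, work over $S_0$ and give each $R$ its spectral norm over $F$. Then $S\mapsto\RG_{\mathrm{arc}}(R,\bgm)$ is a $\BB$-invariant sheaf of complexes. On strictly totally disconnected $S$, its value is $R^\times/(1+R^{\circ\circ})$ in degree zero \cite[Sects.~4 and~5]{S2}. So it agrees with v-cohomology.

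\subsection{The curve as an interval}
We now treat the coefficients for which the ball is not acyclic.

\begin{lem}\label{inv-O}
Let $E_0$ be any local field with residue field $\BF_q$, and let $S\in\Perf$ be given an untilt over $E_0$. Then $\oh^\sharp$ is $\BX$-invariant on $S$. In particular, the structure sheaf $\oh$ of $\Perf$ is $\BX$-invariant.
\end{lem}
\begin{proof}
Let $E_\infty$ be the completion of the field obtained from $E_0$ by adjoining compatible $p$-power roots of a uniformizer. Invariance is local, so it suffices to evaluate on affinoids whose untilt $S^\sharp=\Spa(R^\sharp,R^{\sharp+})$ lies over $E_\infty$.

Let $X_F=Y_F/\varphi^\BZ$ be the curve attached to $F$ and $E_0$. Since $Y_F^\diamond=\Spa F\times_{\BF_q}\Spd E_0$, the sheafification of $S\times\BX$ is the diamond of $X_F\times_{E_0}S^\sharp$. The curve $X_F$ is obtained from an affinoid $Y_{F,[1,q]}$ by gluing its two ends. Its coherent cohomology is computed by the complex
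\begin{equation}\label{two-term}
\oh(Y_{F,[1,q]})\xrightarrow{\ \varphi-1\ }\oh(Y_{F,[1,1]}).
\end{equation}
Both affinoids become affinoid perfectoid over $E_\infty$ \cite[II.1.1]{FS}, and hence over $S^\sharp$. It follows that $X_F\times_{E_0}S^\sharp$ is a qcqs perfectoid space. It also follows that $\RG(S\times\BX,\oh^\sharp)$ is the completed tensor product of~\eqref{two-term} with $R^\sharp$ over $E_0$.

By~\ref{c2}, the map~\eqref{two-term} is surjective with kernel $E_0$. A surjection of Banach spaces over a discretely valued field has a continuous linear section. So the completed tensor product is quasi-isomorphic to $R^\sharp$, as required.

For the last sentence, choose a pseudo-uniformizer $\varpi$ on $S$, and take $E_0=\BF_q(\!(\varpi)\!)$ and $S^\sharp=S$.
\end{proof}

\begin{lem}\label{inv-V}
For a vector bundle $\cV$ on $X_S$, the sheaf $S'\mapsto\RG(X_{S'},\cV)$ is $\BX$-invariant.
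\end{lem}
\begin{proof}
As in~\eqref{two-term}, this sheaf is the fiber of a map between two sheaves of the form $S'\mapsto\cV(Y_{S',[a,b]})$. Each of these is a retract of a finite sum of copies of $S'\mapsto\oh(Y_{S',[a,b]})$. That sheaf is in turn a retract of
\[
S'\mapsto\oh(Y_{S',[a,b]})\,\widehat\otimes_E\,E_\infty=\RG(S'\times_SZ,\oh^\sharp),
\]
where $Z$ is the tilt of $Y_{S,[a,b]}\times_EE_\infty$. This is the direct image of $\oh^\sharp$ along $Z\to S$. It is invariant by Lemma~\ref{inv-O} and~\ref{basic}(i).
\end{proof}

\begin{lem}\label{inv-p}
Let $A$ be an \'etale sheaf of $p$-primary torsion groups on $S$ whose pullback to every geometric point is constant. Then $A$ is $\BX$-invariant.
\end{lem}
\begin{proof}
Lemma~\ref{inv-O} and the Artin--Schreier sequence give the case $A=\BF_p$. Since $S\times\BX$ is qcqs, extensions and filtered colimits give the case of any constant $A$.

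In general, let $f:S\times\BX\to S$ be the projection. \'Etale sheaves have the same \'etale cohomology and v-cohomology \cite[14.7, 14.8]{S1}, and the hypothesis on $A$ is stable under pullback. So it suffices to prove that $A\to Rf_{\et*}f^*A$ is an isomorphism. The strict localizations of $S$ have the form $\Spa(C,C^+)$. By continuity \cite[14.9]{S1}, the corresponding stalk of the target is $\RG(\Spa(C,C^+)\times\BX,A)$. We are thus reduced to the constant case.
\end{proof}

\subsubsection{Finite \'etale covers}\label{inv-fet}
Kedlaya proved that pullback from $S$ to $S\times\BX$ is an equivalence on finite \'etale covers \cite[Thm.~9.1 and Lem.~9.5]{K}. He forms the product over $\BF_p$ and divides by the $p$-th power map of $F$, which gives the same space. Thus the v-stack of finite \'etale covers is $\BX$-invariant, and so is the stack of morphisms between such covers.

\begin{rmk*}
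Neither interval can replace the other. The sheaves $\oh$ and $\BF_p$ are not $\BB$-invariant. The sheaf $\oh^{\sharp\times}$ is not $\BX$-invariant, because of the line bundle $\oh(1)$ on $X_F$. It is not $\BB$-invariant either, but we will see that it is an extension of a $\BB$-invariant sheaf by an $\BX$-invariant one.
\end{rmk*}

\section{Contractibility of meromorphic maps}\label{sec-mero}

In this section, $\BI$ is either $\BB$ or $\BX$.

\subsection{Meromorphic functions}\label{mero}
Define a presheaf of $E$-algebras by
\[
K(S)=\{a/s\mid a\in H_d(S),\ s\in H_d^*(S),\ d\ge1\}=\colim_s\oh(U_s),
\]
and put $\eta_S=\Spec K(S)$. For an affine $E$-scheme $Y$, let $Y(K)$ be the presheaf $S\mapsto Y(K(S))$.

At a geometric point, $K(C)$ is the function field of the curve. By~\ref{c1} and~\ref{c2}, the denominators $s$ are not zero divisors. So the maps $\oh(U_s)\to K(S)$ are injective. Moreover, the locus in $S$ where $f\in K(S)$ is nonzero is open, and $f$ is a unit if and only if this locus is all of $S$. In particular, one of $f$ and $1-f$ is locally a unit.

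We say that $f$ has \emph{height at most $d$} if it can be written as $a/s$ with $a,s$ of degree $d$. At each geometric point, such an $f$ is either zero or has zeros and poles of order at most $d$.

\subsection{A path from \texorpdfstring{$0$ to $1$}{0 to 1}}
Put $t_\infty=\tau(x)\in H_1^*(S_0)$. Choose $t_0\in H_1(S_0)$ outside $Et_\infty$, and set
\[
z=t_0/t_\infty\in K(S_0).
\]
At a geometric point over $S_0$, let $\ord$ denote the order of vanishing at the zero of $t_\infty$. By~\ref{c3}, the map $H_1(F)\to H_1(C)$ is injective. So $t_0$ and $t_\infty$ stay independent over $E$, and $\ord z=-1$.

\begin{lem}\label{path}
There are points $i_0,i_1\in\BI(S_0)$ and a map $h:S_0\times\BI\to K$ such that $h(i_0)=0$, $h(i_1)=1$, and every value of $h$ has height at most $4$.
\end{lem}
\begin{proof}
For $\BI=\BB$, take $i_0=0$, $i_1=1$, and $h(y)=\tau(yx)/t_\infty$.

Now let $\BI=\BX$. The curve $X_S$, the bundle $\oh(1)$ and the bijection $\tau$ are functorial for all maps over $\BF_q$. So any such map $g:S\to\Spa F$ gives a function $g^*z\in K(S)$ of height at most $1$. Pullback by $\varphi$ multiplies both $t_0$ and $t_\infty$ by $\pi$, so it fixes $z$. Therefore $g\mapsto g^*z$ descends to a map $\BX\to K$.

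This map is not constant. Write $t_0=\tau(x')$, where $x'$ is a pseudo-uniformizer of $F$. Since $F$ is algebraically closed, $x\mapsto x'$ extends to a continuous $\BF_q$-embedding $F\to F$. The associated map $\sigma:\Spa F\to\Spa F$ satisfies $\sigma^*t_\infty=t_0$. Thus $\sigma^*z=\sigma^*t_0/t_0$ has no pole at the zero of $t_\infty$, whereas $z$ has one.

It follows that $\sigma^*z-z$ is a nonzero element of the field $K(S_0)$, and its inverse has height at most $2$. We take $i_0=\on{id}$, $i_1=\sigma$, and
\[
h(g)=\frac{g^*z-z}{\sigma^*z-z}.\qedhere
\]
\end{proof}

\subsection{Complements of hypersurfaces}

\begin{prop}\label{open}
Let $\Phi$ be a nonzero polynomial in $n$ variables over $E$, and let $Y\subset\BA^n$ be the locus where $\Phi$ is invertible. Then $Y(K)$ is contractible.
\end{prop}
\begin{proof}
We may work over $S_0$. Let $m$ be the degree of $\Phi$, and let $\Phi_m$ be its homogeneous part of that degree. Choose $v\in E^n$ with $\Phi_m(v)\ne0$. At a geometric point, for $f\in K(C)^n$ and $w\in K(C)$, we have
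\begin{equation}\label{pole}
\ord w<\min(0,\ord f_1,\dots,\ord f_n)\quad\Longrightarrow\quad\Phi(f+wv)\ne0.
\end{equation}
Indeed, $w^{-m}\Phi(f+wv)$ is regular at the zero of $t_\infty$, with value $\Phi_m(v)$.

For $d\ge0$, let $Y_d\subset Y(K)$ consist of those $f$ with $\ord f_j\ge-d$ for all $j$, at all geometric points. Every section of $K$ has finite height, so $Y(K)=\bigcup_dY_d$. By~\ref{basic}(iv) and (v), it suffices to join the inclusion $Y_d\to Y_{d+9}$ to a constant map by a chain of homotopies.

Put $N=d+5$. For $f\in Y_d$ and $i\in\BI$, consider
\[
A(f,i)=f+h(i)z^Nv,\qquad B(f,i)=h(i)f+z^Nv.
\]
All coordinates of $A$ and $B$ have order at least $-d-9$. We check that $\Phi(A)$ and $\Phi(B)$ are units. By~\ref{mero}, this can be done at geometric points.
\begin{itemize}
\item If $h(i)=0$, then $A=f$, so $\Phi(A)\ne0$. Otherwise $\ord(h(i)z^N)\le4-N<-d$, and~\eqref{pole} applies.
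\item We always have $\ord(h(i)f_j)\ge-4-d>-N$, so~\eqref{pole} applies to $B$.
\end{itemize}
Thus $A$ and $B$ are maps $Y_d\times\BI\to Y_{d+9}$. The first joins $f$ to $f+z^Nv$. The second joins $f+z^Nv$ to the constant $z^Nv$.
\end{proof}

\subsection{The torus case}
A torus need not be a rational variety, so Proposition~\ref{open} does not apply to it directly.

\begin{lem}\label{norm}
Let $E'/E$ be a finite separable extension. Embed its residue field in $k$, and let $K'$ be the presheaf of meromorphic functions attached to $E'$. Then $K'\simeq K\otimes_EE'$, and the norm $K'^\times\to K^\times$ is locally surjective.
\end{lem}
\begin{proof}
We use primes for objects attached to $E'$. Since $S$ lies over $k$, we have $X'_S=X_S\times_EE'$. The pullback of $\oh(1)$ and the norm of $\oh'(1)$ come from rank one isocrystals over $k$, and such isocrystals are classified by their slopes. So these bundles are isomorphic to $\oh'([E':E])$ and $\oh(1)$ respectively, naturally in $S$. Pullback and norm preserve the property of being nonzero at all geometric points, and each section of $H'^*_d$ divides its norm. Hence $K'$ and $K\otimes_EE'$ are localizations at cofinal systems of denominators. This proves the first claim.

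Now consider the norm map $H'^*_1\to H_1^*$. By~\ref{c3}, it is a map between the adic spectra of two perfectoid fields. Both spaces have one point, so the map is a v-cover. By~\ref{c4}, a unit of $K$ is locally a product of ratios of sections of $H_1^*$. Lifting these sections to $H'^*_1$ exhibits it locally as a norm.
\end{proof}

\begin{prop}\label{torus}
For every torus $T$ over $E$, the presheaf $T(K)$ is contractible.
\end{prop}
\begin{proof}
We work over $S_0$. The v-topos of $S_0$ is coherent, so it has enough points by Deligne's theorem. Let $E'/E$ be a finite Galois extension which splits $T$, and let $\Gamma$ be its Galois group.

Let $M$ be a stalk of $K'^\times$. Take a subgroup $\Gamma''\subset\Gamma$, with fixed field $E''$. By Lemma~\ref{norm} and~\ref{mero}, the stalk of $K\otimes_EE''$ is a local ring. So Hilbert's Theorem 90 gives $H^1(\Gamma'',M)=0$. Lemma~\ref{norm} for $E'/E''$ gives $\widehat H^0(\Gamma'',M)=0$.

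A module whose Tate cohomology vanishes in two consecutive degrees, for all subgroups, is cohomologically trivial. So is its tensor product with any torsion-free module \cite[Ch.~IX, \S5]{Se}. Hence the presheaf of $\Gamma$-modules
\[
A=T(K')=X_*(T)\otimes_\BZ K'^\times
\]
has cohomologically trivial stalks. After sheafification, we therefore have $H_n(\Gamma,A)=0$ for $n>0$, and the norm identifies $H_0(\Gamma,A)$ with $A^\Gamma=T(K)$.

This says that the geometric realization of the bar construction $[n]\mapsto\bigoplus_{\Gamma^n}A$ has the same sheafification as $T(K)$. Each term is a finite product of copies of $K'^\times$. Now $K'^\times=Y(K)$, where $Y=\on{Res}_{E'/E}\gm$ is the locus in an affine space where the norm form is invertible. So each term is contractible by Proposition~\ref{open}, and we conclude by~\ref{basic}(v).
\end{proof}

\subsection{From tori to reductive groups}

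\begin{prop}\label{group}
The presheaf $G(K)$ is contractible.
\end{prop}
\begin{proof}
The group $G$ is the twist of a quasi-split group $G^*$ by a $G^*_{\mathrm{ad}}$-torsor over $E$. By~\ref{c6}, this torsor becomes trivial over $\eta_S$, locally on $S$. So $G(K)$ is locally isomorphic to $G^*(K)$, and we may assume that $G$ is quasi-split.

Choose a Borel subgroup $B=TU$, and let $\Omega=U^-\times B$ be the big cell. The varieties $U$ and $U^-$ are affine spaces over $E$, and $G(E)$ is Zariski dense in $G$ \cite[21.20, 18.3]{Bo}. By density, there are $g_1,\dots,g_r\in G(E)$ such that the translates $g_j\Omega$ cover $G$.

For a nonempty subset $J\subset\{1,\dots,r\}$, put $\Omega_J=\bigcap_{j\in J}g_j\Omega$. This is a nonempty affine open subscheme which is stable under right multiplication by $B$. A translate of it thus has the form $V\times B$, where $V\subset U^-$ is a nonempty affine open subscheme. Any such subscheme of an affine space is the non-vanishing locus of one polynomial. By Propositions~\ref{open} and~\ref{torus}, the presheaf
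\[
\Omega_J(K)\simeq(V\times U)(K)\times T(K)
\]
is contractible. The union of the sub-presheaves $(g_j\Omega)(K)$ is the colimit of the $\Omega_J(K)$. So it is contractible by~\ref{basic}(v).

It remains to see that every $f\in G(K(S))$ lies locally in this union. Fix a geometric point of $S$. Since $K(C)$ is a field, the value of $f$ there lies in a principal open subset $\{a\ne0\}$ of $G$ which is contained in some $g_j\Omega$. By~\ref{mero}, the function $a(f)$ is a unit on a neighborhood of the point. On that neighborhood, $f$ factors through $g_j\Omega$.
\end{proof}

\section{Proof of Theorems~\ref{thm-main} and~\ref{thm-geom}}\label{sec-proof}

Three steps remain.
\begin{itemize}
\item In~\ref{s-ran}, we show that $\Ran$ is connected with respect to each interval, and hence contractible.
\item In~\ref{s-hecke}, we forget the legs of a modification and then the modification itself. Both forgetful maps are acyclic, which gives Theorem~\ref{thm-geom}.
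\item In~\ref{s-coeff}, we insert the invariant sheaves of Section~\ref{sec-intervals}.
\end{itemize}

\subsection{The Ran space}\label{s-ran}
The presheaf colimit of the $(\Div^1)^I$ sends $S$ to the set of nonempty finite subsets $\xi\subset\Div^1(S)$. This holds even when the colimit is formed in spaces, because the surjections $I\to\xi$ form a category with a final object. The same remark applies to $\Hck_{G,\Ran}$ and $\Gr_{G,\Ran}$.

Let $\Ran^\circ(S)$ consist of those $\xi$ whose elements are divisors of sections $t_1,\dots,t_d\in H_1^*(S)$. We write $\xi=\{t_1,\dots,t_d\}$ and $U_\xi=U_{t_1\cdots t_d}$. By~\ref{c4}, the sheafification of $\Ran^\circ$ is $\Ran$. Union of subsets is a commutative, associative and idempotent operation on both.

\begin{prop}\label{ran}
Let $\BI$ be $\BB$ or $\BX$. Over any affinoid, $\Ran^\circ$ satisfies the hypotheses of Lemma~\ref{semigroup}. In particular, $\Ran$ is contractible.
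\end{prop}
\begin{proof}
The presheaf $\Ran^\circ$ has sections by~\ref{c3}. Let $\xi,\xi'\in\Ran^\circ(S)$.

Suppose first that $\BI=\BX$. Sending $g$ to the divisor of $g^*t_\infty$ defines a map $\BX\to\Div^1$. It is locally surjective by~\ref{c3}, \ref{c4} and~\ref{def-intervals}. After repeating some elements, we can therefore lift $\xi$ and $\xi'$ locally to the same power $\BX^d$. This power is contractible, so $\xi$ and $\xi'$ become locally homotopic.

Now suppose that $\BI=\BB$. The map $(\Div^1)^d\to\Ran$ is symmetric, so by~\ref{c4} it induces a support map $H_d^*\to\Ran$. Write $\xi=\{t_1,\dots,t_d\}$ with $d\ge2$, allowing repetitions. Let $u\in H_1^*(S)$ be \emph{disjoint} from $\xi$, meaning that at no geometric point does it have the same zero as some $t_j$. Write $t_1=\tau(\varpi)$, and for $y\in\BB$ put
\[
\gamma(y)=\tau(y\varpi),\qquad s(y)=\bigl(t_1-\gamma(y)\bigr)\,t_1\cdots t_d+\gamma(y)\,u^d.
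\]
We claim that $s(y)$ is nonzero at every geometric point. If $\gamma(y)=t_1$ there, then $s(y)=t_1u^d$. Otherwise, the first summand vanishes to order at most $1$ at the zero of $u$, while the second vanishes to order at least $2$. This proves the claim.

The support of $s(y)$ is thus a homotopy from $\xi$ to $\{t_1,u\}$. The same construction, with $\{u,u\}$ in place of $\xi$ and $t_1$ in place of $u$, joins $\{u\}$ to $\{u,t_1\}$. So $\xi$ becomes homotopic to $\{u\}$.

It remains to find, locally, one $u$ which is disjoint from both $\xi$ and $\xi'$. We may assume that $S$ lies over $S_0$. Choose infinitely many elements of $H_1(S_0)$ which are linearly independent over $E$. At each point of $S$, all but finitely many of them are disjoint from $\xi\cup\xi'$. Disjointness is an open condition because $\Div^1$ is separated.
\end{proof}

\subsection{The Hecke stack}\label{s-hecke}

\subsubsection{Generic modifications}\label{generic}
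Let $\Hck^\circ(S)$ be the groupoid of tuples $(\xi,\cE,\cE',\alpha)$, where $\xi\in\Ran^\circ(S)$, where $\cE,\cE'\in\Bun_G(S)$, and where $\alpha:\cE\simeq\cE'$ is an isomorphism over $U_\xi$. By~\ref{c5}, its sheafification is $\Hck_{G,\Ran}$.

Let $\Hck^\eta(S)$ be the groupoid of triples $(\cE,\cE',\alpha)$ in which $\alpha$ is an isomorphism over $\eta_S$. We obtain maps
\[
\Hck^\circ\xrightarrow{\ a\ }\Hck^\eta\xrightarrow{\ b\ }\Bun_G\times\Bun_G.
\]
Finally, let $\Bun_G^\eta$ be the sheafification of the presheaf of groupoids whose objects are $G$-bundles on $X_S$ and whose morphisms are isomorphisms over $\eta_S$.

\subsubsection{Proof of Theorem~\ref{thm-geom}}
Let $\BI$ be either interval. By~\ref{basic}(ii), it suffices to show that $a$ and $b$ are acyclic.

Take $\cE,\cE'\in\Bun_G(S)$. By~\ref{c6}, both become trivial over $\eta_S$ after we replace $S$ by a cover. The fiber of $b$ is then $G(K)\times S$, which is contractible by Proposition~\ref{group}.

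Next, take $(\cE,\cE',\alpha)\in\Hck^\eta(S)$. The scheme of isomorphisms from $\cE$ to $\cE'$ is affine and finitely presented over the schematic curve. Since $\oh(U_\xi)\to K(S')$ is injective, the pullback of $\alpha$ to any $S'$ has at most one extension to $U_\xi$. So the fiber of $a$ is the sub-presheaf
\[
J(S')=\{\xi\in\Ran^\circ(S')\mid\alpha\text{ extends to }U_\xi\}.
\]
It satisfies $J\cup\Ran^\circ\subset J$. By finite presentation, $\alpha$ extends to some $U_s$. By~\ref{c4}, the section $s$ is locally a product of sections of $H_1^*$, so $J$ is locally nonempty. Proposition~\ref{ran} and Lemma~\ref{semigroup}(ii) show that $J$ is contractible. \hfill$\square$

\subsection{Coefficients}\label{s-coeff}

\subsubsection{Proof of Theorem~\ref{thm-main}}
By Theorem~\ref{thm-geom} and~\ref{basic}(ii), the map
\begin{equation}\label{unit}
\cF\to\beta_*\beta^*\cF
\end{equation}
is an equivalence whenever $\cF$ is invariant for at least one of the two intervals. The same is true after any base change of $\beta$.

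(i) The \'etale and solid categories are full subcategories of derived categories of v-sheaves. So it suffices to show that~\eqref{unit} is an equivalence for their objects. For solid sheaves, and for torsion prime to $p$, this follows from~\ref{b1}.

The ring $\Lambda$ is the product of its $p$-primary part and its prime-to-$p$ part. We may therefore assume that $\Lambda$ is killed by a power of $p$. Let $A$ be a cohomology sheaf of an object of $D_{\et}(\Bun_G,\Lambda)$. Every geometric point $\Spa(C,C^+)$ admits a map to $S_0$ over $k$. By~\ref{c6}, each geometric point of $\Bun_G$ therefore factors through $S_0$. \'Etale sheaves on $S_0$ are constant. So Lemma~\ref{inv-p} applies to the pullback of $A$ to any affinoid, and $A$ is $\BX$-invariant.

For motives $M,N$ on $\Bun_G$, apply~\eqref{unit} to the sheaf in~\ref{b2} and take global sections.

(ii) Apply~\eqref{unit} to the two stacks in~\ref{inv-fet}.

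(iii) The first assertion follows from Lemma~\ref{inv-V}. The second follows from Lemma~\ref{inv-O}, since invariance is local.

(iv) Over $\Spd\breve E$, there are exact sequences of v-sheaves
\begin{gather*}
1\to\mu_{p^\infty}\to1+\oh^{\sharp\circ\circ}\xrightarrow{\ \log\ }\oh^\sharp\to0,\\
1\to1+\oh^{\sharp\circ\circ}\to\oh^{\sharp\times}\to\bgm\to1.
\end{gather*}
For the second, note that $r\mapsto r^\sharp$ is locally surjective on units, and that $r-1$ is topologically nilpotent exactly when $r^\sharp-1$ is.

By the first sequence and Lemmas~\ref{inv-O} and~\ref{inv-p}, the sheaf $1+\oh^{\sharp\circ\circ}$ is $\BX$-invariant. By~\ref{b3}, the sheaf $\bgm$ is $\BB$-invariant. So~\eqref{unit} is an equivalence for both outer terms of the second sequence, and hence for $\oh^{\sharp\times}$. Degrees $0$ and $1$ give the statement about invertible modules. \hfill$\square$

\subsubsection{Proof of Corollary~\ref{cor-sht}}
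The map $\Sht_{b,b'}\to\Spa C$ is acyclic for both intervals, by Theorem~\ref{thm-geom}. Part (i) now follows from~\ref{b1}, \ref{inv-fet}, and Lemmas~\ref{inv-O} and~\ref{inv-p}.

The geometrically trivial locus of $\Bun_G\times\Spa C$ is the open substack $[\Spa C/\underline{G(E)}]$ \cite[III.2.4]{FS}. The representation $V$ defines an \'etale sheaf on it which is constant on geometric points. As in the proof of Theorem~\ref{thm-main}(i), we get
\[
\RG(\Gr^1,V)\simeq\RG([\Spa C/\underline{G(E)}],V).
\]
Each space $\Spa C\times\underline{G(E)}^n$ is a disjoint union of strictly totally disconnected spaces. So the \v Cech complex of the cover by $\Spa C$ identifies the right side with the complex of locally constant cochains. This proves (ii). \hfill$\square$

\subsubsection{Proof of Corollary~\ref{cor-hecke}}
By~\ref{c6}, the stack $\Bun_G^\eta$ is the classifying stack of $G(K)$. So $D_{\et}(\Bun_G^\eta,\Lambda)$ is the limit of the cosimplicial category $D_{\et}(G(K)^\bullet,\Lambda)$. Each functor
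\[
D_{\et}(\Spd k,\Lambda)\to D_{\et}(G(K)^n,\Lambda)
\]
is fully faithful, by Proposition~\ref{group} and the proof of Theorem~\ref{thm-main}(i). Every component of an object of the limit is pulled back from degree $0$, so it lies in the image of this functor. The limit is therefore that of the constant diagram with value $D_{\et}(\Spd k,\Lambda)$. \hfill$\square$

\end{document}
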